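\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Del}{\operatorname{Del}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hinf}{\widehat{\infty}}

\begin{document}

\title{A geometric triangulation theorem for cusped hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete non-compact hyperbolic $3$-manifold of finite volume can be decomposed into ideal tetrahedra of positive volume, and that an orientable one with at least two cusps has infinitely many such decompositions. Existence is also proved for orientable manifolds with compact totally geodesic boundary. The proofs use weighted Delaunay subdivisions whose weights are chosen separately in each polyhedron, subject to linear constraints along the faces.
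\end{abstract}

\maketitle

\section{Introduction}

Thurston \cite{Th} constructed hyperbolic metrics on link complements by gluing ideal tetrahedra, and such gluings have become the standard way to compute with hyperbolic $3$-manifolds. By a \emph{cusped hyperbolic $3$-manifold} we mean a connected, complete, non-compact hyperbolic $3$-manifold $M=\HH^3/\Gamma$ of finite volume, orientable or not. A \emph{torus cusp} is a cusp whose cross-section is a torus. Every cusp of an orientable manifold is of this kind. An \emph{ideal polyhedron} is the convex hull of finitely many points at infinity that do not all lie on one circle, so it has positive volume.

\begin{definition}\label{Def: tessellation}
An \emph{ideal tessellation} of $M$ is a $\Gamma$-invariant, locally finite, face-to-face tessellation of $\HH^3$ by ideal polyhedra, called cells, with finitely many $\Gamma$-orbits of cells. The number of these orbits is its \emph{size}. A \emph{geometric ideal triangulation} is an ideal tessellation whose cells are all tetrahedra.
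\end{definition}

\begin{remark}
Epstein--Penner \cite{EP} proved that every cusped hyperbolic $3$-manifold has an ideal tessellation. Each cell can be cut into tetrahedra, but the two cells adjacent to a face may then induce different triangulations on it. The usual repair is to insert flat tetrahedra, of volume zero \cite{PP}.
\end{remark}

The geometric triangulation conjecture, usually attributed to Thurston, asserts that every cusped hyperbolic $3$-manifold has a geometric ideal triangulation; see \cite{Pe,FHH,Zh}. The work of Dadd--Duan \cite{DD} and Futer--Hamilton--Hoffman \cite{FHH} raises the further question of which manifolds have infinitely many. Our main theorem proves the conjecture, and answers the question for all orientable manifolds with more than one cusp.

\begin{theorem}\label{Thm: main}
Let $M$ be a cusped hyperbolic $3$-manifold.
\begin{description}
\item[(a)] $M$ has a geometric ideal triangulation. In fact, every ideal tessellation of $M$ can be subdivided into one.
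\item[(b)] If $M$ has at least two cusps, one of which is a torus cusp, then $M$ has geometric ideal triangulations with arbitrarily many tetrahedra.
\end{description}
\end{theorem}

There is a parallel conjecture for manifolds with geodesic boundary \cite{FP,Zh}. A \emph{partially truncated polyhedron} is obtained from a convex polyhedron in the projective model, whose vertices are ideal or hyperideal and whose edges all meet $\HH^3$, by cutting off each hyperideal vertex along its polar plane.

\begin{theorem}\label{Thm: boundary}
Every orientable hyperbolic $3$-manifold of finite volume with non-empty compact totally geodesic boundary has a face-to-face decomposition into partially truncated tetrahedra of positive volume, whose truncation faces form the boundary.
\end{theorem}

\begin{remark}
Geometric ideal triangulations were known for several families, including punctured torus bundles and two-bridge link complements \cite{Gu}, certain long Dehn fillings \cite{GS,HP}, and manifolds whose Epstein--Penner tessellation satisfies a combinatorial condition \cite{WYY}. The closest general results hold in finite covers. Luo--Schleimer--Tillmann \cite{LST} showed that some finite cover of $M$ has a geometric ideal triangulation. Futer--Hamilton--Hoffman \cite{FHH} showed that some finite cover has infinitely many, a property first established for the figure-eight knot complement in \cite{DD}. Theorem \ref{Thm: main} removes the cover from the first result. For orientable $M$, it shows that any finite cover with two cusps will do in the second.

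In the compact case with geodesic boundary, Feng--Ge--Hua \cite{FGH} and Zhao \cite{Zh} realize a given topological triangulation geometrically if all its edges have valence at least $10$ and $9$, respectively. We know of no earlier proof of Theorem \ref{Thm: main} or Theorem \ref{Thm: boundary}, although the existence argument is short enough that it may have been found independently.
\end{remark}

\begin{remark}
By Theorem \ref{Thm: main}(a), every cusped hyperbolic $3$-manifold has an ideal triangulation with a strict angle structure. Hodgson--Rubinstein--Segerman \cite{HRS} obtained this under a homological hypothesis. Also, the geometric triangulation assumed by Neumann--Zagier \cite{NZ} in their study of Dehn filling always exists.
\end{remark}

Our method has parallels with the proof of Xu--Zheng's uniformization theorem for decorated surfaces \cite{XZ}, which builds on Bobenko--Lutz \cite{BL}. There the triangulation is not fixed in advance: it is the weighted Delaunay triangulation selected by weights at the vertices. The weights are subject to a constraint, and an extremal problem is solved by letting one weight run away from the others and studying the star of its vertex. We work one dimension higher, without using their theorems.

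With one weight for each cusp, the weighted Delaunay construction produces only finitely many tessellations \cite{Ak}, and they need not be triangulations. The new step is to give every polyhedron its own weights, and to require only that the weights on the two sides of a face differ by a linear function. By Euler's formula, the unknowns outnumber these constraints unless every cell is a tetrahedron. For part (b), we shrink one cusp until no cell has two vertices in it, and then let the weights around it grow quadratically. Several ingredients are classical. Subdivisions defined by weights are the regular subdivisions of polytope theory \cite{DRS}, and counting heights against coplanarity conditions is familiar from scene analysis \cite{Wh}. The star of a small cusp was described and exploited in \cite{GS,FHH}.

Section \ref{Sec: preliminaries} recalls the Epstein--Penner construction and studies weighted Delaunay subdivisions of a polyhedron and of the star of a cusp. Section \ref{Sec: proofs} begins with a refinement theorem, Theorem \ref{Thm: refinement}, which gives Theorem \ref{Thm: main}(a) and Theorem \ref{Thm: boundary}. We then reduce Theorem \ref{Thm: main}(b) to Theorem \ref{Thm: key}, and prove the latter by letting the weight of the cusp tend to a critical value.

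\section{Preliminaries on decorated polyhedra}\label{Sec: preliminaries}

\subsection{Ideal tessellations and the Epstein--Penner construction}

Give $\R^4=\R\times\C\times\R$ the Lorentzian form $\langle x,x\rangle=|x_1|^2-x_0x_2$. Then $\HH^3$ is the set of rays in $\{\langle x,x\rangle<0,\ x_0>0\}$, and its isometries are induced by linear maps. The points $z\in\C\cup\{\infty\}$ of the sphere at infinity are the rays through
\[
\hat z=(1,z,|z|^2),\qquad \hinf=(0,0,1).
\]
The linear functions $\ell$ on $\R^4$ correspond bijectively to the pairs of a number $\alpha\in\R$ and a real affine function $a$ on $\C$, by
\begin{equation}\label{Eq: linear}
\ell(\hat z)=\alpha|z|^2+a(z),\qquad \ell(\hinf)=\alpha .
\end{equation}

From now on, a \emph{polyhedron} is a pointed convex polyhedral cone with non-empty interior in $\R^4$. Its faces of dimension $1$, $2$ and $3$ are called vertices, edges and faces, as for the $3$-dimensional polytope that is its cross-section. We represent a vertex by a vector spanning it, and identify an ideal polyhedron with the cone spanned by its ideal vertices.

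\begin{lemma}\label{Lem: free}
No non-trivial element of $\Gamma$ preserves an ideal polyhedron or a face of one.
\end{lemma}

\begin{proof}
If $\gamma$ does, then some power $\gamma^k$ multiplies each vertex vector by a positive number. There are at least three vertices, and their pairwise products are non-zero and preserved by $\gamma^k$. So all these numbers are $1$, and $\gamma^k$ fixes a point of $\HH^3$. Since $\Gamma$ acts freely and is torsion-free, $\gamma=1$.
\end{proof}

Choose a $\Gamma$-invariant family of horoballs, one at each parabolic fixed point. Let $d(z)$ be the Euclidean diameter of the horoball at $z\in\C$ in the upper half-space model. If $\infty$ is a parabolic fixed point, let $d(\infty)$ be the reciprocal of the height of its horoball. The vectors $\hat z/d(z)$ form a $\Gamma$-invariant set, and the description of their convex hull can be stated as follows.

\begin{theorem}[\cite{EP}]\label{Thm: EP}
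Consider the linear functions $\ell$ with $\ell(\hat z)\geq d(z)$ at every parabolic fixed point $z$. Among the cones spanned by the sets $\{\hat z:\ell(\hat z)=d(z)\}$, those with non-empty interior are the cells of an ideal tessellation of $M$.
\end{theorem}

\subsection{A decorated polyhedron}

Let $C$ be a polyhedron or a face of one. A \emph{subdivision} of $C$ is a face-to-face covering of $C$ by cones of the same dimension, each spanned by vertices of $C$. In particular, edges are never subdivided.

A \emph{decoration} of $C$ is a real function $h$ on the union of its vertex rays, with $h(tv)=th(v)$ for $t>0$. Let $H(C)$ be the space of decorations modulo restrictions of linear functions. For a polyhedron $P$ with $n_P$ vertices and a face $F$ with $n_F$ vertices,
\[
\dim H(P)=n_P-4,\qquad \dim H(F)=n_F-3 .
\]
Restriction to a face gives a linear map $H(P)\to H(F)$, and a linear isomorphism between faces induces an isomorphism between their spaces $H$.

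A \emph{majorant} of $h$ is a linear function $\ell$ with $\ell\geq h$ at every vertex. Its \emph{contact set} $S_\ell$ consists of the vertices where $\ell=h$, and $C_\ell$ denotes the cone spanned by $S_\ell$. The \emph{weighted Delaunay subdivision} $\Del(C,h)$ is the collection of those $C_\ell$ that have the same dimension as $C$. The next lemma is standard \cite{DRS}. We include its proof because we will reuse it for an infinite polyhedron.

\begin{lemma}\label{Lem: Delaunay}
Let $h$ be a decoration of $C$, with class $[h]\in H(C)$.
\begin{description}
\item[(1)] $\Del(C,h)$ is a subdivision of $C$, and it depends only on $[h]$.
\item[(2)] If $C$ is a polyhedron, the subdivision induced on a face $F$ is $\Del(F,h|_F)$.
\item[(3)] $\Del(C,h)$ has more than one cell if and only if $[h]\neq0$.
\end{description}
\end{lemma}

\begin{proof}
(1) If $x=\sum c_vv$ with all $c_v\geq0$, and $\ell$ is a majorant, then
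\begin{equation}\label{Eq: duality}
\ell(x)\geq\sum c_vh(v),
\end{equation}
with equality exactly when the coefficients are supported in $S_\ell$. Let $x\in C_\ell\cap C_{\ell'}$. Applying \eqref{Eq: duality} to expressions of $x$ supported in $S_\ell$ and in $S_{\ell'}$ gives $\ell(x)=\ell'(x)$. Hence $C_\ell\cap C_{\ell'}$ is spanned by $S_\ell\cap S_{\ell'}$. It is the subset of $C_\ell$ where the non-negative function $\ell'-\ell$ vanishes, and similarly for $C_{\ell'}$. Thus the cones meet face-to-face.

By linear programming duality, every $x\in C$ has an expression and a majorant giving equality in \eqref{Eq: duality}. So the finitely many cones $C_\ell$ cover $C$, and then so do those of full dimension. Adding a linear function to $h$ does not change the collection of contact sets.

(2) A majorant on $C$ restricts to one on $F$, and $C_\ell\cap F$ is spanned by $S_\ell\cap F$. The intersections $C_\ell\cap F$ of full dimension in $F$ therefore belong to $\Del(F,h|_F)$. They cover $F$, so they exhaust it.

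(3) If $h$ is linear, then $C=C_h$ is a cell. Conversely, if $C_\ell=C$, then $S_\ell$ contains every extreme ray of $C$, so $h=\ell$ at all vertices.
\end{proof}

The following count is the reason that the method works in dimension three.

\begin{lemma}\label{Lem: Euler}
If a polyhedron $P$ has $m_P$ faces, then
\[
\dim H(P)-\frac12\sum_{F\subset P}\dim H(F)=\frac{m_P-4}{2}.
\]
This number is positive unless $P$ is a tetrahedron, in which case it is zero.
\end{lemma}

\begin{proof}
Let $e_P$ be the number of edges. Since $\sum_F n_F=2e_P$ and $n_P-e_P+m_P=2$, the left side equals $n_P-4-e_P+\frac32m_P=\frac12m_P-2$.
\end{proof}

\subsection{A decorated cusp}\label{Sub: cusp}

Fix a lattice $L\subset\C$, acting by translations. These are induced by linear maps that send $\hat z$ to $\widehat{z+w}$ and fix $\hinf$. Let $X\subset\C$ be a non-empty $L$-invariant set with $X/L$ finite.

A \emph{Delaunay polygon} of $X$ is the convex hull of $X\cap\partial D$, where $D$ is an open disk that misses $X$ and has at least three points of $X$ on its boundary. These polygons tessellate $\C$. The \emph{base} of a Delaunay polygon is the cone spanned by the vectors $\hat z$ at its vertices, and its \emph{chimney} is the cone spanned by the base and $\hinf$. By the usual lifting to the paraboloid, the union of the chimneys is the convex cone $U(X)$ spanned by $\hinf$ and all $\hat z$ with $z\in X$. The bases are the faces of $U(X)$, and $U(X)$ contains a horoball at $\infty$.

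\begin{lemma}\label{Lem: small weight}
Let $\mu'<\mu$ be real numbers, and let $\tau>0$ be sufficiently small. For every Delaunay polygon $Q$ of $X$ there is a linear function $\ell$ such that $\ell(\hinf)=\tau$, $\ell(\hat z)>\mu'$ for all $z\in\C$, and $\ell(\hat z)\geq\mu$ for all $z\in X$, with equality on $X$ exactly at the vertices of $Q$.
\end{lemma}

\begin{proof}
If the circumcircle of $Q$ is $|z-c|=R$, take $\ell(\hat z)=\tau(|z-c|^2-R^2)+\mu$. Only finitely many radii $R$ occur, so it suffices that $\tau R^2<\mu-\mu'$ for each of them.
\end{proof}

A function $f:X\to\R$ is \emph{quasi-periodic} if
\begin{equation}\label{Eq: quasi}
f(z)=\operatorname{Re}(\beta z^2)+p(z),
\end{equation}
where $\beta\in\C$ and $p$ is $L$-periodic. The pair $(\beta,p)$ is determined by $f$. Let $H(X)$ be the real vector space of quasi-periodic functions modulo constants. For $w\in L$, the difference $f(z+w)-f(z)$ is affine in $z$, hence linear in $\hat z$. So the decoration $\hat z\mapsto f(z)$ defines a class in $H(F)$ for each base $F$, and these classes are $L$-equivariant.

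\begin{lemma}\label{Lem: Euler torus}
If there are $m$ orbits of bases under $L$, then
\[
\dim H(X)-\frac12\sum_{F \bmod L}\dim H(F)=1+\frac m2 .
\]
\end{lemma}

\begin{proof}
Let the Delaunay tessellation of the torus $\C/L$ have $n$ vertices and $e$ edges. Then $\dim H(X)=n+1$. Since $n-e+m=0$, we have $\sum_F(n_F-3)=2e-3m=2n-m$.
\end{proof}

For $f$ as in \eqref{Eq: quasi} and $\tau>|\beta|$, decorate $U(X)$ by $\hat z\mapsto f(z)$ and $\hinf\mapsto\tau$. Define majorants and contact sets as before, and let $\cS(f,\tau)$ be the collection of cones with non-empty interior that are spanned by contact sets.

\begin{lemma}\label{Lem: cusp subdivision}
Let $\tau>|\beta|$.
\begin{description}
\item[(1)] $\cS(f,\tau)$ is an $L$-invariant, locally finite, face-to-face decomposition of $U(X)$ into ideal polyhedra, with finitely many $L$-orbits of cells.
\item[(2)] It induces $\Del(F,f|_F)$ on every base $F$.
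\item[(3)] A cell of $\cS(f,\tau)$ without the vertex $\infty$ is also a cell of $\cS(f,\tau')$ whenever $|\beta|<\tau'<\tau$.
\end{description}
\end{lemma}

\begin{proof}
Let $\ell$ be a majorant, written as in \eqref{Eq: linear}, so that $\alpha\geq\tau$. The quadratic form $B(z)=|z|^2-\operatorname{Re}(\beta z^2)/\alpha$ satisfies
\[
(1-|\beta|/\tau)|z|^2\leq B(z)\leq2|z|^2 .
\]
For some $c\in\C$ we can write
\begin{equation}\label{Eq: growth}
\ell(\hat z)-f(z)=\alpha B(z-c)-p(z)+\mathrm{const}.
\end{equation}
Choose $r$ such that every point of $\C$ is within distance $r$ of $X$. A contact point $z\in X$ minimizes \eqref{Eq: growth} over $X$. Comparing it with a point of $X$ nearest to $c$ gives
\[
B(z-c)\leq2r^2+2\max|p|/\tau .
\]
So the parts of the contact sets that lie in $\C$ have uniformly bounded diameter.

For $w\in L$, the formula $\ell'(\hat z)=\ell(\widehat{z-w})+f(z)-f(z-w)$ defines a linear function with the same $\alpha$. It is a majorant, and its contact set is the translate of $S_\ell$ by $w$. Hence the contact sets are finite, they are permuted by $L$, and they fall into finitely many orbits. Their cones form a locally finite family in the affine chart $x_0=1$, and they meet face-to-face by the argument of Lemma \ref{Lem: Delaunay}(1).

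To see that they cover, let $x$ be an interior point of $U(X)$. Then $x$ is a combination, with positive coefficients, of finitely many vertices that span $\R^4$. Majorants exist: take $\alpha=\tau$ and let $a$ be a large constant. Every majorant is bounded below at these vertices by the decoration, so the majorants with $\ell(x)$ below a given bound form a compact set. Thus $\ell(x)$ attains its minimum at some majorant $\ell_0$. The quantity $\ell(\hat z)-f(z)$ tends to $+\infty$ with $|z|$, uniformly for $\ell$ near $\ell_0$. Therefore a linear function near $\ell_0$ is a majorant as soon as it dominates the decoration on the finite set $S_{\ell_0}$. By minimality and Farkas' lemma, $x$ lies in the cone spanned by $S_{\ell_0}$. Local finiteness now shows that the cones with non-empty interior cover $U(X)$. This proves (1).

Part (2) follows as in Lemma \ref{Lem: Delaunay}(2). For (3), such a cell comes from a majorant with $\alpha>\tau$, which remains a majorant with the same contact set when $\tau$ is decreased.
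\end{proof}

\section{The proofs of Theorem \ref{Thm: main} and Theorem \ref{Thm: boundary}}\label{Sec: proofs}

\subsection{Decorations with constraints}

The existence statements follow from a theorem that involves no metric.

\begin{definition}
A \emph{gluing pattern} consists of finitely many polyhedra, a partition of the set of their faces into pairs, and for each pair $\{F,F'\}$ a linear isomorphism $\varphi:F\to F'$. The two faces of a pair are distinct, but they may belong to the same polyhedron. A \emph{refinement} is a choice of a subdivision of each polyhedron such that every $\varphi$ carries the subdivision of $F$ to that of $F'$.
\end{definition}

A refinement is again a gluing pattern. The new faces inside an old polyhedron are paired by the identity, and the pieces of old faces are paired by the maps $\varphi$. Moreover, a refinement of a refinement is a refinement. Indeed, the subdivisions of two cells inside an old polyhedron agree on a common face, and edges are never subdivided, so the resulting cells still meet face-to-face.

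\begin{theorem}\label{Thm: refinement}
Every gluing pattern has a refinement consisting of tetrahedra.
\end{theorem}

\begin{proof}
The cells of a refinement are spanned by vertices of the original polyhedra, so there are only finitely many refinements. Choose one, $\mathcal P$, with the largest number of cells, and regard it as a gluing pattern. Consider the linear map
\begin{align*}
\Phi:\bigoplus_{P\in\mathcal P}H(P)&\longrightarrow\bigoplus_{\{F,F'\}}H(F),\\
(h_P)&\longmapsto\big(h_P|_F-h_{P'}|_{F'}\circ\varphi\big).
\end{align*}
Here one face $F$ is chosen from each pair, and $P$ and $P'$ are the polyhedra to which $F$ and $F'$ belong. Every face lies in exactly one pair, and paired faces have the same number of vertices. So Lemma \ref{Lem: Euler} gives
\begin{equation}\label{Eq: count}
\dim\ker\Phi\geq\sum_{P\in\mathcal P}\Big(\dim H(P)-\frac12\sum_{F\subset P}\dim H(F)\Big)=\sum_{P\in\mathcal P}\frac{m_P-4}{2}.
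\end{equation}

Suppose that some $P\in\mathcal P$ is not a tetrahedron. Then \eqref{Eq: count} provides a non-zero element $(h_P)$ of $\ker\Phi$. By Lemma \ref{Lem: Delaunay}(1) and (2), the subdivisions $\Del(P,h_P)$ agree on paired faces, so they form a refinement of $\mathcal P$. By Lemma \ref{Lem: Delaunay}(3), this refinement has more cells than $\mathcal P$. This contradicts maximality.
\end{proof}

\begin{remark}
A single element of $\ker\Phi$ need not produce tetrahedra, even if it is generic. What matters is that the same count applies again after every subdivision. For example, a cube contributes four unknowns and, sharing each of its six faces, only three constraints.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Thm: main}(a)]
An ideal tessellation exists by Theorem \ref{Thm: EP}. Given any one, choose a cell from each $\Gamma$-orbit. Elements of $\Gamma$ pair the faces of these cells by linear maps, and by Lemma \ref{Lem: free} no face is paired with itself. This is a gluing pattern. Refine it by Theorem \ref{Thm: refinement}, and transport the subdivisions to all cells by $\Gamma$. This is well defined because the cells have trivial stabilizers.

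The result is $\Gamma$-invariant and face-to-face. Each of its cells is spanned by four linearly independent null vectors, so it is an ideal tetrahedron of positive volume.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: boundary}]
Realize the universal cover $\widetilde M$ as the subset of $\HH^3$ defined by $\langle x,\nu\rangle\leq0$, where $\nu$ runs over the outward unit normals of its boundary planes. By Kojima's theorem \cite{Ko} (see also \cite{FP}), $M$ is obtained from finitely many partially truncated polyhedra by pairing their lateral faces isometrically, and the truncation faces form $\partial M$. Lifted to $\widetilde M$, each piece has the form $P\cap\widetilde M$, where $P$ is a polyhedron whose vertices are parabolic fixed points or normals $\nu$. The pairings are induced by deck transformations, which map faces of these polyhedra linearly onto one another.

Since $\partial M$ is compact, distinct boundary planes are at positive distance, and none of them has a parabolic fixed point on its circle at infinity. Thus distinct vertices $u,v$ satisfy
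\begin{equation}\label{Eq: products}
\langle u,v\rangle<0,\quad\text{and}\quad\langle u,v\rangle<-1\ \text{ if both are normals}.
\end{equation}
In particular, the proof of Lemma \ref{Lem: free} applies, and the polyhedra $P$ form a gluing pattern.

Let $T$ be a tetrahedron of the refinement given by Theorem \ref{Thm: refinement}. By \eqref{Eq: products}, every edge of $T$ meets the interior of $\widetilde M$, so $T\cap\widetilde M$ has positive volume. If the normal $\nu$ is not a vertex of $T$, then $\langle\cdot,\nu\rangle<0$ on $T\setminus\{0\}$. Hence $T\cap\widetilde M$ is $T$ truncated along the polar planes of its own hyperideal vertices and no others. These partially truncated tetrahedra give the required decomposition.
\end{proof}

\subsection{Reduction to Theorem \ref{Thm: key}}

For the rest of the paper, $M$ is as in Theorem \ref{Thm: main}(b). Place a torus cusp at $\infty$, so that its stabilizer in $\Gamma$ is a lattice $L$ of translations. By Theorem \ref{Thm: main}(a), it suffices to find ideal tessellations of arbitrarily large size.

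\begin{definition}
An ideal tessellation is \emph{adapted} if its cells with vertex $\infty$ are the chimneys of a set $X$ as in Subsection \ref{Sub: cusp}, and $X$ is disjoint from the orbit $\Gamma\infty$. Its cells with no vertex in $\Gamma\infty$ are called \emph{ordinary}.
\end{definition}

In an adapted tessellation, each chimney has exactly one vertex in $\Gamma\infty$. Therefore the sets $\gamma U(X)$, $\gamma\in\Gamma/L$, have disjoint interiors, and together with the ordinary cells they fill $\HH^3$.

\begin{lemma}\label{Lem: adapted}
$M$ has an adapted tessellation.
\end{lemma}

\begin{proof}
Start with pairwise disjoint horoballs. The diameters $d(z)$, $z\in\C$, are bounded, and only finitely many $L$-orbits of them exceed any given positive number. Let $Y$ be the set of parabolic fixed points outside $\Gamma\infty$. It is non-empty because $M$ has a second cusp. The function $d$ attains a maximum $\mu$ on $Y$, on a set $X$ with $X/L$ finite, and $d\leq\mu'$ on $Y\setminus X$ for some $\mu'\in(0,\mu)$.

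Now multiply $d$ on $\Gamma\infty$ by a small $\varepsilon>0$, which shrinks the horoballs of that cusp equivariantly. For small $\varepsilon$, the new weights satisfy $d\leq\mu'$ at all finite parabolic fixed points outside $X$, and Lemma \ref{Lem: small weight} applies with $\tau=d(\infty)$. The linear functions of that lemma show that the chimneys of $X$ are cells of the tessellation in Theorem \ref{Thm: EP}. They fill a horoball at $\infty$, so no other cell has $\infty$ as a vertex.
\end{proof}

Fix an adapted tessellation, and let $P_1,\dots,P_k$ represent the $\Gamma$-orbits of its ordinary cells (possibly $k=0$). An element
\[
(h,f)\in H(P_1)\oplus\dots\oplus H(P_k)\oplus H(X)
\]
extends equivariantly to all ordinary cells and to the bases of all $\gamma U(X)$. A face $F$ with no vertex in $\Gamma\infty$ has on each side either an ordinary cell or a translate of a chimney with base $F$. So it receives two classes in $H(F)$. Let $\cK$ be the space of those $(h,f)$ for which the two classes agree on every such face.

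\begin{lemma}\label{Lem: dimension}
$\dim\cK\geq2$.
\end{lemma}

\begin{proof}
Each $\Gamma$-orbit of such faces $F$ imposes $\dim H(F)$ linear conditions. By Lemma \ref{Lem: free}, the orbit occurs exactly twice in the list formed by the faces of $P_1,\dots,P_k$ and the bases of $U(X)$ modulo $L$. Lemma \ref{Lem: Euler} and Lemma \ref{Lem: Euler torus} give
\[
\dim\cK\geq\sum_{i=1}^k\frac{m_{P_i}-4}{2}+1+\frac m2\geq\frac32 .\qedhere
\]
\end{proof}

Let $(h,f)\in\cK$, with $f$ as in \eqref{Eq: quasi}, and let $\tau>|\beta|$. Replace each $P_i$ by $\Del(P_i,h_i)$, replace $U(X)$ by $\cS(f,\tau)$, and transport these by $\Gamma$. By Lemma \ref{Lem: Delaunay}(2) and Lemma \ref{Lem: cusp subdivision}, the pieces agree on common faces. We obtain an ideal tessellation $\cD(h,f,\tau)$ of $M$, whose size is at least the number of $L$-orbits of cells of $\cS(f,\tau)$.

For $|\beta|=1$, choose a square root of $\beta$ and put $\lambda(z)=\operatorname{Im}(\beta^{1/2}z)$. Then
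\begin{equation}\label{Eq: rank one}
|z|^2-\operatorname{Re}(\beta z^2)=2\lambda(z)^2 .
\end{equation}
Call such a $\beta$ \emph{irrational} if $\lambda$ is injective on $L$. All but countably many points of the unit circle are irrational.

\begin{lemma}\label{Lem: reduction}
Suppose that the sizes of the ideal tessellations of $M$ are bounded. Then for some adapted tessellation, $\cK$ contains an element whose coefficient $\beta$ is irrational.
\end{lemma}

\begin{proof}
Among the adapted tessellations, consider those for which $|X/L|$ is smallest, and among these choose one of largest size. We claim that the linear map $\cK\to\C$, $(h,f)\mapsto\beta$, is injective. Let $(h,f)$ be a non-zero element of its kernel, so that $f$ is periodic.

If $f$ is constant, then some $h_i$ is non-zero, and the class of $f$ on each base is zero. Subdivide the ordinary cells by $h$ and keep the chimneys. This gives an adapted tessellation with the same $X$ and larger size, a contradiction.

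If $f$ is not constant, let $X'\subsetneq X$ be the set where it attains its maximum $\mu$, and let $\mu'$ be its maximum on $X\setminus X'$. Apply Lemma \ref{Lem: small weight} to $X'$. For small $\tau>0$, it shows that the chimneys of $X'$ are cells of $\cS(f,\tau)$. So $\cD(h,f,\tau)$ is adapted, with $X'$ in place of $X$. This contradicts the minimality of $|X/L|$.

The claim is proved. By Lemma \ref{Lem: dimension}, the map $\cK\to\C$ is then surjective.
\end{proof}

It remains to prove the following statement about a single decorated cusp.

\begin{theorem}\label{Thm: key}
Let $f$ be quasi-periodic, with $|\beta|=1$ and $\beta$ irrational. Then the number of $L$-orbits of cells of $\cS(f,\tau)$ is unbounded as $\tau\downarrow1$.
\end{theorem}

Indeed, if the sizes of the ideal tessellations of $M$ were bounded, then Lemma \ref{Lem: reduction} and Theorem \ref{Thm: key} would give tessellations $\cD(h,f,\tau)$ of unbounded size. So Theorem \ref{Thm: key} implies Theorem \ref{Thm: main}(b).

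\subsection{Behaviour of the star of the cusp at the critical weight}

We first show that no triangle survives in the star of $\infty$ as $\tau$ tends to its critical value.

\begin{lemma}\label{Lem: no triangle}
Let $f$ be as in Theorem \ref{Thm: key}, and let $\tau_j\downarrow1$. Suppose that $z_0,z_1,z_2\in X$ and $\infty$ are vertices of a common cell of $\cS(f,\tau_j)$ for every $j$. Then $z_0,z_1,z_2$ are collinear in $\C$.
\end{lemma}

\begin{proof}
Suppose that they are not. By hypothesis, there are affine functions $a_j$ such that $\tau_j|z|^2+a_j(z)\geq f(z)$ on $X$, with equality at $z_0,z_1,z_2$. These three equalities determine $a_j$, so $a_j$ converges to an affine function $a$. By \eqref{Eq: rank one}, the function
\[
G(z)=2\lambda(z)^2+a(z)-p(z)
\]
is non-negative on $X$ and vanishes at each $z_i$. For $w\in L$, the periodicity of $p$ gives
\[
0\leq G(z_i+w)-G(z_i)=2\lambda(w)^2+b_i(w),
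\]
where $b_i$ is the linear form
\[
b_i(w)=4\lambda(z_i)\lambda(w)+a(w)-a(0).
\]
Using both $w$ and $-w$, we obtain
\begin{equation}\label{Eq: b}
|b_i(w)|\leq2\lambda(w)^2\qquad(w\in L).
\end{equation}

Since $\beta$ is irrational, $\lambda(L)$ is dense in $\R$. Choose $w_s\in L$ with $0\neq\lambda(w_s)\to0$. Then $|w_s|\to\infty$, and a subsequence of $w_s/|w_s|$ converges to a unit vector in $\ker\lambda$. By \eqref{Eq: b}, $b_i$ vanishes on this vector, so $b_i=c_i\lambda$ for some $c_i\in\R$. Applying \eqref{Eq: b} again gives $|c_i|\leq2|\lambda(w_s)|\to0$. Thus $b_0=b_1=b_2=0$.

It follows that $\lambda(z_0)=\lambda(z_1)=\lambda(z_2)$. So the three points are collinear, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: key}}

Suppose that the number of orbits is bounded. Let $\mathcal C_\tau$ be the set of cells of $\cS(f,\tau)$ without the vertex $\infty$. By Lemma \ref{Lem: cusp subdivision}(3), this set grows as $\tau$ decreases. So for all $\tau$ close to $1$ it equals a fixed set $\mathcal C$, which is finite modulo $L$.

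For each such $\tau$, choose a cell of $\cS(f,\tau)$ with vertex $\infty$, and a face $F_\tau$ of this cell that does not contain $\infty$. There are two possibilities. Either $F_\tau$ lies in a base $F$ of $U(X)$, and then it is a cell of $\Del(F,f|_F)$. Or $F_\tau$ is shared with another cell. That cell cannot have the vertex $\infty$, since otherwise $\infty$ would belong to the common face, so it lies in $\mathcal C$. In both cases, $F_\tau$ belongs to a set of faces that is independent of $\tau$ and finite modulo $L$.

After translating by $L$, we may therefore assume that $F_{\tau_j}$ is one and the same face along a sequence $\tau_j\downarrow1$. Its hyperplane does not contain $\hinf$, so it has three vertices that are not collinear in $\C$. This contradicts Lemma \ref{Lem: no triangle}. Theorem \ref{Thm: key} is proved, and with it Theorem \ref{Thm: main}(b).
\qed

\begin{remark}
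For manifolds with exactly one cusp we obtain existence, but we do not know whether there are always infinitely many geometric ideal triangulations. The second cusp is used only in Lemma \ref{Lem: adapted}. With a single cusp, all vertices of a chimney lie in one $\Gamma$-orbit. The translates of the star of $\infty$ then overlap, and they cannot be subdivided independently. We also make no claim in dimensions greater than three, since the count \eqref{Eq: count} rests on Euler's formula for $3$-dimensional polytopes.
\end{remark}

\end{document}
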